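\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\GJ}{G_{\rm Jac}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[Differences of Jacobians]
{A class number congruence, and abelian varieties which are not differences of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct abelian varieties $A$ over $\Q$ such that no product of $A$ with Jacobians is isogenous over $\Q$ to a product of Jacobians. More generally, over any infinite finitely generated field, the Grothendieck group of abelian varieties up to isogeny, taken modulo Jacobians, maps onto every countable torsion abelian group. The obstruction is a congruence, modulo the class number of an imaginary quadratic field, for the action of inertia on the reduction of a Jacobian.
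\end{abstract}

\maketitle

Call an abelian variety $A$ over a field $k$ a \emph{difference of Jacobians} if there are curves $C$ and $C'$ over $k$ and an isogeny over $k$,
$$A\times J(C')\longrightarrow J(C).$$
Here and below, curves are smooth and projective, but need not be connected or geometrically connected, and $J(C)=\Pic^0(C)$. Thus a product of Jacobians is a Jacobian. The Prym variety of any finite cover of curves is a difference of Jacobians.

It is classical that every abelian variety is an isogeny factor of a Jacobian. On the other hand, there are abelian varieties over $\bar\Q$ of every dimension $g\geq 4$ which are not isogenous to the Jacobian of any connected curve, by the work of Chai and Oort [4] and Tsimerman [18]; see also Masser and Zannier [15]. By a theorem of de Gaay Fortman and Schreieder [10], no power of a very general complex principally polarized abelian variety of dimension $g\geq 4$ is isogenous to a product of Jacobians. None of these results allows an auxiliary factor $J(C')$. The difficulty with such a factor is that nothing is known about it, not even a bound on its dimension.

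To formulate the problem, Qiu [16] recently introduced the group $\GJ(k)$. This is the free abelian group on the isogeny classes of simple abelian varieties over $k$, modulo the classes of Jacobians. The class $[A]\in\GJ(k)$ is zero exactly when $A$ is a difference of Jacobians. Qiu expects $\GJ(\C)$ to be very large. He asks whether a very general principally polarized abelian variety of dimension $g\geq 4$ has a class of infinite order [16, Question 2], and whether for some $g$ the principally polarized abelian varieties of dimension $g$ give uncountably many classes [16, Question 3]. We are not aware of any field for which $\GJ(k)$ was known to be nonzero.

We prove that $\GJ(k)$ is very large for every infinite finitely generated field $k$: it maps onto every countable torsion abelian group (Theorem \ref{fg}). In particular, there are abelian varieties over $\Q$ whose $L$-functions cannot be obtained by multiplying and dividing $L$-functions of curves. We also prove that the analogue of Qiu's Question 3 over $\C(t)$ has a positive answer, and that for $g\geq 11$ the generic principally polarized abelian variety of dimension $g$ is not a difference of Jacobians over its field of definition (Theorem \ref{pp}). These results remain true, a fortiori, if one admits only geometrically connected curves in the definition of $\GJ(k)$.

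Over $\C$ itself we obtain much less. We point out that Qiu's Question 2 has a negative answer for $g=4,5,6$ (Theorem \ref{small}). We do not decide that question for $g\geq 7$, nor whether $\GJ(\C)$ is nonzero.

The following notation is used throughout. Let $D<-4$ be the discriminant of an imaginary quadratic field, $h$ its class number, and $n=-D$. Let $\chi$ be the associated quadratic character, which is odd and primitive modulo $n$, and is extended by zero to the integers not prime to $n$. Dirichlet's formula reads
\begin{equation}\label{dirichlet}
h=-\sum_{a \bmod n}\chi(a)\left\{\frac an\right\},
\end{equation}
where $\{x\}$ is the fractional part of $x$. Let $\kappa$ be an algebraically closed field in which $n$ is invertible, and let $W$ be a finite dimensional representation over $\kappa$ of the group $\mu_n$ of $n$-th roots of unity in $\kappa$. Write $W_a$ for the subspace on which each $\zeta\in\mu_n$ acts as $\zeta^a$, and put
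$$s(W)=\sum_{a\bmod n}\chi(a)\dim W_a .$$

Our obstruction comes from the following congruence.

\begin{theorem}\label{hecke}
If $\mu_n$ acts on a curve $Y$ over $\kappa$, then $s(H^1(Y,\OO_Y))$ is divisible by $h$.
\end{theorem}

This is essentially classical. The appearance of the class number in such multiplicities was discovered by Hecke [13] for modular curves, and the general calculation is that of Chevalley and Weil [5]; see also Ewing [7]. We include a proof, since we need disconnected curves and positive characteristic.

Abelian varieties with complex multiplication by $\Z[\zeta_n]$ satisfy no such congruence. This does not by itself give an obstruction, because an automorphism of $A$ has no reason to act on the curves $C$ and $C'$. However, if we twist $A$ by a ramified character, the automorphism becomes the action of an inertia group on the reduction of $A$, and the inertia group does act on the reductions of all curves. The action of tame inertia on N\'eron models was studied by Edixhoven [6], and for Jacobians by Halle [12]. What we need is a variant of their invariants which is defined in the presence of wild ramification, and is unchanged by all isogenies, including those of degree divisible by the residue characteristic.

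\section{Curves and abelian varieties with automorphisms}

\begin{proof}[Proof of Theorem \ref{hecke}]
We let $\mu_n$ act on functions by pull-back; the opposite convention only changes the sign of $s$. We may assume that $\mu_n$ permutes the components of $Y$ transitively, so that $Z=Y/\mu_n$ is a connected curve. If an element $\zeta\neq 1$ acts as the identity on one component of $Y$, then it does so on all of them, since $\mu_n$ is commutative. In that case no faithful character of $\mu_n$ occurs in $H^1(Y,\OO_Y)$, and $s=0$. We may therefore assume that the action is generically free. For $\pi:Y\to Z$, the eigensheaves in the decomposition
$$\pi_*\OO_Y=\bigoplus_{a\bmod n}L_a$$
are then line bundles.

Let $z\in Z$, let $y\in Y$ lie over $z$, and let $\mu_e$ be the stabilizer of $y$. Choose a local parameter $u$ at $y$ such that $\xi^*u=\xi^bu$ for all $\xi\in\mu_e$, where $b$ is prime to $e$. The completed stalk of $\pi_*\OO_Y$ at $z$ is induced from the representation $\kappa[[u]]$ of $\mu_e$. Hence a generator of $L_a$ at $z$ vanishes at $y$ to the order $r$ determined by $0\leq r<e$ and $br\equiv a \bmod e$. Its $n$-th power is a function on $Z$ which vanishes at $z$ to order $nr/e$. Choose $b'$ with $bb'\equiv 1\bmod e$, and put $c_z=b'n/e$. Then $r/e=\{c_za/n\}$, and the multiplication map $L_a^{\otimes n}\to\OO_Z$ shows that
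$$\deg L_a=-\sum_z\left\{\frac{c_za}{n}\right\},$$
the sum being over the branch points.

For $a$ prime to $n$, the dimension of $H^0(Z,L_a)$ is $1$ if $Y$ has $n$ components, and is $0$ otherwise. By Riemann--Roch, there is therefore an integer $\delta$ such that
$$\dim H^1(Y,\OO_Y)_a=\delta+\sum_z\left\{\frac{c_za}{n}\right\}$$
for all $a$ prime to $n$. Now $\sum_a\chi(a)=0$, and for every integer $c$,
$$\sum_{a\bmod n}\chi(a)\left\{\frac{ca}{n}\right\}=-\chi(c)h.$$
Indeed, for $c$ prime to $n$ this is \eqref{dirichlet} after a change of variable. For other $c$, the number $\{ca/n\}$ depends only on $a$ modulo a proper divisor of $n$, and the sum is zero because $\chi$ is primitive. Thus $s(H^1(Y,\OO_Y))=-h\sum_z\chi(c_z)$.
\end{proof}

We shall say that $\kappa$ is \emph{admissible} (for $D$) if it has characteristic $0$, or characteristic $p$ with $\chi(p)=1$.

Let $\Gamma$ be a finite group with a surjective homomorphism $\theta:\Gamma\to\mu_n$, and let $\Gamma_0$ be the kernel of $\theta$. The order of $\Gamma_0$ may be divisible by the characteristic. If $\Gamma$ acts on an abelian variety $B$ over $\kappa$, let $B_0$ be the abelian subvariety which is the image of the endomorphism $\sum_{\gamma\in\Gamma_0}\gamma$. The group $\Gamma/\Gamma_0=\mu_n$ acts on $B_0$, and we define
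$$s(B)=s(\Lie B_0).$$
This integer is additive in products. It is unchanged if $\Gamma$ is replaced by a finite group mapping onto it, since this only replaces the endomorphism above by a positive multiple.

\begin{lemma}\label{isogeny}
Assume that $\kappa$ is admissible.

(a) The integer $s(B)$ is unchanged by $\Gamma$-equivariant isogenies.

(b) If $\Gamma$ acts on a curve $Y$ over $\kappa$, then $s(J(Y))$ is divisible by $h$.
\end{lemma}

\begin{proof}
An equivariant isogeny $B'\to B$ restricts to an equivariant isogeny $B'_0\to B_0$. So in part $(a)$ we may assume that $\Gamma=\mu_n$. In characteristic $0$ an isogeny is an isomorphism on Lie algebras, and there is nothing more to prove.

In characteristic $p$, let $M$ and $M'$ be the contravariant Dieudonn\'e modules of $B$ and $B'$. These are free modules over the Witt vectors of $\kappa$ with an injective Frobenius-semilinear operator $F$, and $M/FM$ is the dual of $\Lie B$. The isogeny identifies $M$ with a submodule of finite colength in $M'$. As $p$ does not divide $n$, we have $M=\bigoplus M_a$, where $\zeta$ acts on $M_a$ by the Teichm\"uller lift of $\zeta^a$, and similarly for $M'$. By semilinearity, $FM_a\subset M_{pa}$. Put
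$$d_a=\dim(\Lie B)_a,\qquad d'_a=\dim(\Lie B')_a,\qquad l_a={\rm length}(M'_a/M_a),$$
so that $d_{pa}$ is the length of $M_{pa}/FM_a$. Computing the length of $M'_{pa}/FM_a$ in two ways gives
$$d'_{pa}+l_a=d_{pa}+l_{pa}.$$
Multiplying by $\chi(pa)=\chi(a)$ and summing over $a$, we obtain $s(B')=s(B)$.

For part $(b)$, consider $q:Y\to Y_0=Y/\Gamma_0$. On the Jacobian of each component of $Y_0$, the map $q_*q^*$ is multiplication by a positive integer. The endomorphism $\sum_{\gamma\in\Gamma_0}\gamma$ of $J(Y)$ equals $q^*\nu q_*$, where $\nu$ is again multiplication by a positive integer on the Jacobian of each component. Therefore $q^*$ is a $\mu_n$-equivariant isogeny from $J(Y_0)$ onto $J(Y)_0$. Since $\Lie J(Y_0)=H^1(Y_0,\OO_{Y_0})$, the assertion follows from part $(a)$ and Theorem \ref{hecke}.
\end{proof}

\section{Reduction of Jacobians}

Let $K$ be a field which is complete for a discrete valuation $v:K^\times\to\Z$, with uniformizer $t$, and whose residue field $\kappa$ is algebraically closed and admissible. We identify the $n$-th roots of unity in $K$ and in $\kappa$. Every unit of $K$ is an $n$-th power, so the character
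$$\theta(\gamma)=\gamma(t^{1/n})/t^{1/n}$$
of the absolute Galois group of $K$ does not depend on $t$. Its image is $\mu_n$.

Let $A$ be an abelian variety over $K$. Choose a finite Galois extension $L$ of $K$ which contains $t^{1/n}$ and over which $A$ has semistable reduction [3, 7.4]. Let $\mathcal N$ be the N\'eron model of $A_L$. The identity component of its special fibre is an extension of an abelian variety $B$ by a torus. By the N\'eron mapping property, the semilinear action of $\Gamma=\Gal(L/K)$ on $A_L$ extends to $\mathcal N$. As $\Gamma$ acts trivially on $\kappa$, it acts on $B$ by automorphisms of abelian varieties over $\kappa$. On points, this action is the reduction of the Galois action on $\mathcal N^0(\OO_L)\subset A(L)$. Using $\theta:\Gamma\to\mu_n$, we define
$$s_K(A)=s(B).$$
For a semistable abelian variety, the identity component of the N\'eron model commutes with finite base change [3, 7.4]. Hence $s_K(A)$ does not depend on $L$. For the same reason, if $A$ has good reduction over $K$, then $\Gamma$ acts trivially on $B$, and $s_K(A)=0$.

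\begin{theorem}\label{local}
The integer $s_K(A)$ is additive in products and is unchanged by isogenies over $K$. It is divisible by $h$ if $A$ is a Jacobian. Therefore $s_K$ defines a homomorphism
$$\GJ(K)\longrightarrow\Z/h.$$
\end{theorem}

\begin{proof}
Additivity is clear. If $\phi:A\to A'$ is an isogeny, there is an isogeny $\psi:A'\to A$ such that $\psi\phi$ and $\phi\psi$ are multiplication by a positive integer. The same is then true of the induced maps between $B$ and $B'$, formed with a common field $L$. These maps are therefore isogenies, and they are $\Gamma$-equivariant. Lemma \ref{isogeny}$(a)$ gives $s_K(A)=s_K(A')$.

Let now $A=J(C)$. By the semistable reduction theorem for curves, we can choose $L$ so that each component of $C_L$ is geometrically connected, has a rational point, and has semistable reduction. The components of genus $0$ do not contribute to the Jacobian, and we discard them. Let $\mathcal C$ be the disjoint union of the minimal regular models over $\OO_L$ of the remaining components. It is semistable, and by the uniqueness of minimal regular models, the semilinear action of $\Gamma$ extends to $\mathcal C$. Thus $\Gamma$ acts by $\kappa$-automorphisms on the normalization $Y$ of the special fibre of $\mathcal C$.

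The identity map of $A_L$ extends to an isomorphism $\Pic^0_{\mathcal C/\OO_L}\cong\mathcal N^0$, by [3, 9.5, Theorem 4]. The extension is unique, and hence commutes with $\Gamma$. Pull-back to $Y$ identifies the abelian quotient of the special fibre of $\Pic^0_{\mathcal C/\OO_L}$ with $J(Y)$, by [3, 9.2, Example 8]. So $B\cong J(Y)$ equivariantly, and Lemma \ref{isogeny}$(b)$ shows that $h$ divides $s_K(A)$.
\end{proof}

To see that this homomorphism is not zero we use twists. Let $A$ be an abelian variety over a field $k$ in which $n$ is invertible, with an action of the group scheme $\mu_n$, and let $f\in k^\times$. The twist $A^f$ is the form of $A$ which has the same points over a separable closure of $k$, but on which an element $\gamma$ of the Galois group acts by
$$P\longmapsto \frac{\gamma(f^{1/n})}{f^{1/n}}\cdot\gamma(P).$$
Twisting commutes with extension of the base field. A polarization of $A$ which is preserved by $\mu_n$ gives one of the same degree on $A^f$.

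\begin{lemma}\label{twist}
Let $A$ be an abelian variety over $K$ with an action of $\mu_n$, and with good reduction $\bar A$. Then $s_K(A^f)=0$ if $v(f)=0$, and $s_K(A^f)=s(\Lie\bar A)$ if $v(f)=1$.
\end{lemma}

\begin{proof}
If $v(f)=0$, then $f$ is an $n$-th power, and $A^f\cong A$ has good reduction. If $v(f)=1$, take $L=K(f^{1/n})$. Over $L$ the twist becomes isomorphic to $A$, so $B=\bar A$. The original action of $\Gamma$ on $A(L)$ reduces to the trivial action on $\bar A(\kappa)$. Hence the twisted action of $\gamma$ reduces to the automorphism $\theta(\gamma)$ of $\bar A$.
\end{proof}

A CM type for $\Q(\zeta_n)$ is a subset $\Phi$ of $(\Z/n)^\times$ containing exactly one element of each pair $\{a,-a\}$. For any fractional ideal $\mathfrak a$ of $\Z[\zeta_n]$, the complex torus $\C^\Phi/\mathfrak a$ is an abelian variety with an action of $\mu_n$, and the value of $s$ on its Lie algebra is
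$$s(\Phi)=\sum_{a\in\Phi}\chi(a).$$
Since $\chi(-a)=-\chi(a)$, we can choose each of the $\varphi(n)/2$ signs in this sum freely. From now on we choose $\Phi$ so that
\begin{equation}\label{type}
s(\Phi)=1 \text{ if $\varphi(n)/2$ is odd},\qquad s(\Phi)=2\text{ if $\varphi(n)/2$ is even}.
\end{equation}

\section{Finitely generated fields}

\begin{theorem}\label{fg}
Let $k$ be an infinite field which is finitely generated over its prime field. Then $\GJ(k)$ maps onto every countable torsion abelian group. In particular, for each $N\geq 1$ there is an abelian variety $A$ over $k$ such that $A^N$ is not a difference of Jacobians.
\end{theorem}

\begin{proof}
We first fix a set $\mathcal V$ of discrete valuations of $k$. If $k$ is a number field, $\mathcal V$ is the set of its finite places. Otherwise $k$ is a finite extension of a rational function field $k_1(x)$, and $\mathcal V$ is the set of valuations given by the maximal ideals of the integral closure of $k_1[x]$ in $k$. In both cases $\mathcal V$ is the set of primes of a Dedekind domain with fraction field $k$. Hence an abelian variety over $k$ has good reduction at all but finitely many $v\in\mathcal V$. For each $v\in\mathcal V$, let $k_v$ be the completion, and fix a complete discretely valued extension $K_v$ of $k_v$ with ramification index $1$ and algebraically closed residue field.

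By a theorem of Yamamoto [19], for any positive integer $M$ and any prime $p$, there are infinitely many imaginary quadratic fields in which $p$ splits and whose class number is divisible by $M$. Given $m\geq 1$, we may therefore choose $D<-4$ such that $2m$ divides $h$, and such that $\chi(p)=1$ if $k$ has characteristic $p>0$.

\begin{lemma}\label{global}
For such a $D$, there are infinitely many $v\in\mathcal V$ for which the residue field of $K_v$ is admissible, and for which there is an abelian variety $A$ over $k$ with $s_{K_v}(A_{K_v})\in\{1,2\}$.
\end{lemma}

\begin{proof}
An abelian variety with complex multiplication is defined, together with its endomorphisms, over a number field, and it acquires good reduction everywhere over a finite extension [17, Theorem 6]. Apply this to $\C^\Phi/\Z[\zeta_n]$. We get a finite Galois extension $E\subset\C$ of $\Q$ containing $\zeta_n$, and an abelian scheme $\mathcal A$ over $R=\OO_E[1/n]$ with an action of $\mu_n$. The weight spaces of $\mu_n$ in $\Lie\mathcal A$ are projective $R$-modules, of rank $1$ for $a\in\Phi$ and of rank $0$ otherwise. So $s$ has the value $s(\Phi)$ on the Lie algebra of every geometric fibre of $\mathcal A$.

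Let $k_0=E$ if $k$ has characteristic $0$. If $k$ has characteristic $p$, let $k_0$ be a residue field of $R$ of characteristic $p$, which exists because $p\nmid n$. In both cases $k_0$ is a finite Galois extension of the prime field of $k$.

There are infinitely many $v\in\mathcal V$ such that $k_0$ embeds in $k_v$ and $K_v$ has admissible residue field. If $k$ is a number field, take the places over the primes $p\nmid n$ which split completely in $E$; these primes are congruent to $1$ modulo $n$. In the remaining cases admissibility holds for all $v$, since the residue characteristic is that of $k$. Take an element $\alpha$ which generates over the prime field a finite extension containing $k_0$, and take $v$ over the minimal polynomial of $\alpha$ in $k_1[x]$. The minimal polynomial of $\alpha$ over the prime field has a simple root in the residue field of $v$, hence a root in $k_v$, and so $k_0$ embeds in $k_v$. Varying $\alpha$ gives infinitely many $v$.

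Fix such a $v$, and let $k'=kk_0$, a finite Galois extension of $k$ in which $v$ splits completely. The $k$-embeddings $\tau_1,\dots,\tau_d$ of $k'$ in $k_v$, where $d=[k':k]$, give distinct valuations of $k'$. By weak approximation there is an $f\in k'^\times$ such that
$$v(\tau_1f)=1,\qquad v(\tau_if)=0\quad\text{for } i>1.$$
Let $A$ be the Weil restriction from $k'$ to $k$ of $(\mathcal A_{k'})^f$. Then
$$A_{K_v}\cong\prod_{i=1}^d\left(\mathcal A_{k'}\otimes_{\tau_i}K_v\right)^{\tau_if}.$$
Each composite $R\to k'\to K_v$ takes values in the valuation ring. Hence $\mathcal A_{k'}\otimes_{\tau_i}K_v$ has good reduction, and its reduction is a geometric fibre of $\mathcal A$. By Lemma \ref{twist}, the first factor of the product contributes $s(\Phi)$ to $s_{K_v}$, and the others contribute $0$. The lemma now follows from \eqref{type}.
\end{proof}

For each $m\geq 1$, choose a discriminant $D_m$ as above, with class number $h_m$. Choose a valuation $v_m$ and an abelian variety $A_m$ as in Lemma \ref{global}, in such a way that the $v_m$ are distinct. Extension of scalars to $K_{v_m}$ takes Jacobians to Jacobians and isogenies to isogenies. So Theorem \ref{local}, applied with the discriminant $D_m$, gives a homomorphism
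$$\rho_m:\GJ(k)\longrightarrow\Z/h_m.$$
A given abelian variety has good reduction at almost all $v_m$, and is therefore killed by almost all $\rho_m$. Thus we obtain a homomorphism
$$\rho=(\rho_m):\GJ(k)\longrightarrow\bigoplus_{m\geq 1}\Z/h_m.$$
Since $\rho_m[A_m]$ is $1$ or $2$, and $2m$ divides $h_m$, the order of $\rho[A_m]$ is divisible by $m$.

By Kulikov's theorem [11, Theorem 18.1], a subgroup of a direct sum of cyclic groups is a direct sum of cyclic groups. So the image of $\rho$ is a direct sum of cyclic groups of prime power order. As it has elements of all orders, for every prime power $q$ infinitely many of these summands have order divisible by $q$. A countable torsion abelian group is generated by countably many elements of prime power order. We can assign distinct summands to these generators so that the order of each generator divides the order of its summand. Sending all other summands to zero gives the required surjection.

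The last assertion of the theorem follows because $\GJ(k)$ is generated by the classes $[A]$ and is not killed by $N$.
\end{proof}

Take $k=\Q$, and let $A$ be an abelian variety with $[A]\neq 0$. Then there is no identity
$$L(A,s)=\prod_i L(H^1(C_i),s)^{e_i},\qquad e_i\in\Z,$$
with finitely many curves $C_i$ over $\Q$, even up to finitely many Euler factors. Indeed, after moving the factors with $e_i<0$ to the left, such an identity would say that $A\times J(C')$ and $J(C)$ have the same Frobenius polynomials at almost all primes, for suitable curves $C$ and $C'$. By Faltings' theorem [9] they would be isogenous.

\section{Principally polarized abelian varieties}

We first say what we mean by the generic principally polarized abelian variety of dimension $g$. Let $S$ be the moduli space of complex principally polarized abelian varieties of dimension $g$ with a symplectic level $3$ structure. It is a smooth irreducible variety and carries a universal family $\mathcal U$. The group $G={\rm Sp}_{2g}(\F_3)$ acts compatibly on $S$ and $\mathcal U$. To make the action on the base faithful, we multiply $S$ by the regular representation $V$ of $G$, and put
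$$k_g=\C(S\times V)^G.$$
By Galois descent, $\mathcal U$ gives a principally polarized abelian variety $U_g$ over $k_g$. This is the generic one.

\begin{theorem}\label{pp}
(a) For $g\geq 11$, the principally polarized abelian varieties of dimension $g$ over $\C(t)$ give uncountably many classes in $\GJ(\C(t))$.

(b) If $N[U_g]=0$ in $\GJ(k_g)$, then $N$ is divisible by the class number of $\Q(\sqrt{-\ell})$ for every prime $\ell\equiv 3\bmod 4$ with $7\leq\ell\leq 2g+1$. In particular, $U_g$ is not a difference of Jacobians over $k_g$ when $g\geq 11$.
\end{theorem}

\begin{proof}
Take $D=-\ell$, with $\ell$ as in part $(b)$, and write $\zeta=\zeta_\ell$. As $(\ell-1)/2$ is odd, the CM type of \eqref{type} has $s(\Phi)=1$. We recall the standard argument that some $\C^\Phi/\mathfrak a$ has a principal polarization preserved by $\mu_\ell$.

Let $E=\Q(\zeta)$, with maximal real subfield $E^+$. The inverse different of $E$ is generated by the purely imaginary element $\xi_0=(\zeta-\zeta^{-1})/\ell$. Choose $c\in E^+$ such that $c\xi_0$ has positive imaginary part under all the embeddings in $\Phi$. The extension $E/E^+$ is ramified at a finite prime, so by class field theory the norm maps the class group of $E$ onto the narrow class group of $E^+$. Hence there are a fractional ideal $\mathfrak a$ and a totally positive $b\in E^+$ with $bc\,\mathfrak a\bar{\mathfrak a}=\OO_E$. The form ${\rm Tr}_{E/\Q}(bc\,\xi_0\,\bar xy)$ on $\mathfrak a$ is then a unimodular Riemann form on $\C^\Phi/\mathfrak a$, and it is invariant under $\mu_\ell$.

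Let $X$ be the product of $\C^\Phi/\mathfrak a$ with a principally polarized abelian variety of dimension $g-(\ell-1)/2$ on which $\mu_\ell$ acts trivially. Thus $\mu_\ell$ acts on $X$ preserving a principal polarization, $\dim X=g$, and $s(\Lie X)=1$.

For part $(a)$, take $\ell=23$, for which $h=3$. For $x\in\C$, let $X_x$ be the twist of $X_{\C(t)}$ by $t-x$. It is principally polarized. By Lemma \ref{twist}, its invariant over $K=\C((t-y))$ is $1$ for $y=x$, and is $0$ for all other $y\in\C$. By Theorem \ref{local}, the classes $[X_x]$ are distinct.

For part $(b)$, choose a level structure on $X$, and let $z\in S$ be the corresponding point. The action of $\mu_\ell$ on $X[3]$ is faithful. It gives an embedding $\mu_\ell\subset G$ under which $\mu_\ell$ fixes $z$ and acts on the fibre $\mathcal U_z=X$ in the given way. Let $\OO$ be the local ring of $S\times V$ at $(z,0)$. Choose a regular system of parameters $x_1,\dots,x_r$ of $\OO$ consisting of eigenvectors, say $\zeta^*x_i=\zeta^{a_i}x_i$ with $1\leq a_i\leq\ell$. Choose $f_1,\dots,f_r\in\C[[t]]$ algebraically independent over $\C(t)$, put $t=u^\ell$, and define
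$$\OO\subset\C[[x_1,\dots,x_r]]\longrightarrow\C[[u]],\qquad x_i\longmapsto u^{a_i}f_i(t).$$
The images of the $x_i$ are algebraically independent over $\C$, and $r=\dim(S\times V)$. So this map is injective on $\OO$. It is equivariant for the action $u\mapsto\zeta u$, and therefore gives an embedding of $k_g$ in $K=\C((t))$.

Over $L=\C((u))$, the abelian variety $U_g$ is the generic fibre of the pull-back of $\mathcal U$ to $\C[[u]]$. Its descent datum to $K$ is given by the action of $\mu_\ell$ on $\mathcal U$. Hence its reduction is $X$, with $\Gal(L/K)$ acting through $\theta$ or its inverse, and $s_K((U_g)_K)=\pm1$. By Theorem \ref{local}, $N[U_g]=0$ implies that $h$ divides $N$. The last assertion is the case $\ell=23$.
\end{proof}

In small dimensions the situation over $\C$ is the opposite one, as follows quickly from known uniformization theorems.

\begin{theorem}\label{small}
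The class in $\GJ(\C)$ of a general principally polarized abelian variety of dimension $g$ is zero for $g=4,5$, and has finite order for $g=6$.
\end{theorem}

\begin{proof}
For $g=4,5$, a general principally polarized abelian variety is the Prym variety of an \'etale double cover of smooth curves, by a theorem going back to Wirtinger; see [2]. It is therefore a difference of Jacobians.

For $g=6$, Alexeev, Donagi, Farkas, Izadi and Ortega [1] prove that a general $A$ is the Prym--Tyurin variety of a cover $C\to\mathbb P^1$ of degree $27$ whose monodromy group is the Weyl group $W$ of $E_6$. This means that $A$ is the image of $\Delta-1$ on $J(C)$, where $\Delta$ is the correspondence given on the fibres by the incidence relation among the $27$ lines of a cubic surface.

We now argue as Kani and Rosen do in [14]. Let $\tilde C$ be the Galois closure of the cover, with $C=\tilde C/H$. For a $\Z[W]$-lattice $M$, let $J_M$ be the identity component of ${\rm Hom}_W(M,J(\tilde C))$. Up to isogeny, this is an additive functor of $M\otimes\Q$, and it takes $\Z[W/H']$ to $J(\tilde C/H')$ for every subgroup $H'$. Since $\Delta$ comes from a $W$-endomorphism of $\Z[W/H]$, the variety $A$ is isogenous to $J_M$, with $M$ the image of $\Delta-1$ on $\Z[W/H]$. By Artin's induction theorem, a positive multiple of $M\otimes\Q$ is a difference of permutation representations. The same multiple of $[A]$ is zero.
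\end{proof}

\vspace{4mm}
\noindent{\bf Remark 1:}
The obstruction is not caused by the lack of a principal polarization. In Lemma \ref{global}, take $k=\Q$ and $D=-23$, and start from the principally polarized variety $\C^\Phi/\mathfrak a$ of the last section, over a number field over which the polarization is also defined. Twisting and Weil restriction preserve principal polarizations, so we get a principally polarized $A$ over $\Q$ with $[A]\neq 0$. There are also absolutely simple examples. By [16, Theorem 1], $A\times A'$ is isogenous to a Jacobian for some absolutely simple $A'$ over $\Q$, and then $[A']=-[A]\neq0$.

\vspace{4mm}
\noindent{\bf Remark 2:}
The condition $\chi(p)=1$ cannot be dropped from Lemma \ref{isogeny}$(a)$. The Frobenius isogeny $B\to B^{(p)}$ raises the eigenvalues of $\mu_n$ on the Lie algebra to the $p$-th power, and so multiplies $s$ by $\chi(p)$. For related appearances of Bernoulli numbers and cyclotomic CM types, in the stable homology of symplectic groups, see [8].

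\vspace{4mm}
\noindent{\bf Remark 3:}
Our homomorphisms take values in finite groups, and the invariant of an abelian variety becomes zero once it acquires semistable reduction. So the method does not produce elements of infinite order, and it says nothing over algebraically closed fields or finite fields. We do not know whether $\GJ(\Q)$ has an element of infinite order, or whether $\GJ(\C)$, $\GJ(\bar\Q)$ and $\GJ(\F_q)$ are nonzero.

\vspace{1cm}

\noindent{\bf \Large Bibliography}

\vspace{5mm}

[1] V. Alexeev, R. Donagi, G. Farkas, E. Izadi, A. Ortega: {\it The uniformization of the moduli space of principally polarized abelian 6-folds}, J. reine angew. Math. 761 (2020) 163--217.

[2] A. Beauville: {\it Prym varieties and the Schottky problem}, Invent. Math. 41 (1977) 149--196.

[3] S. Bosch, W. L\"utkebohmert, M. Raynaud: {\it N\'eron Models}, Springer, 1990.

[4] C.-L. Chai, F. Oort: {\it Abelian varieties isogenous to a Jacobian}, Annals of Math. 176 (2012) 589--635.

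[5] C. Chevalley, A. Weil: {\it \"Uber das Verhalten der Integrale 1. Gattung bei Automorphismen des Funktionenk\"orpers}, Abh. Math. Sem. Univ. Hamburg 10 (1934) 358--361.

[6] B. Edixhoven: {\it N\'eron models and tame ramification}, Compositio Math. 81 (1992) 291--306.

[7] J. Ewing: {\it The image of the Atiyah--Bott map}, Math. Z. 165 (1979) 53--71.

[8] T. Feng, S. Galatius, A. Venkatesh: {\it The Galois action on symplectic K-theory}, Invent. Math. 230 (2022) 225--319.

[9] G. Faltings: {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983) 349--366.

[10] O. de Gaay Fortman, S. Schreieder: {\it Abelian varieties with no power isogenous to a Jacobian}, arXiv:2401.06577.

[11] L. Fuchs: {\it Infinite Abelian Groups}, vol. I, Academic Press, 1970.

[12] L. H. Halle: {\it Galois actions on N\'eron models of Jacobians}, Ann. Inst. Fourier 60 (2010) 853--903.

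[13] E. Hecke: {\it \"Uber ein Fundamentalproblem aus der Theorie der elliptischen Modulfunktionen}, Abh. Math. Sem. Univ. Hamburg 6 (1928) 235--257.

[14] E. Kani, M. Rosen: {\it Idempotent relations and factors of Jacobians}, Math. Ann. 284 (1989) 307--327.

[15] D. Masser, U. Zannier: {\it Abelian varieties isogenous to no Jacobian}, Annals of Math. 191 (2020) 635--674.

[16] C. Qiu: {\it A note on Jacobians with prescribed factors}, arXiv:2606.04344.

[17] J.-P. Serre, J. Tate: {\it Good reduction of abelian varieties}, Annals of Math. 88 (1968) 492--517.

[18] J. Tsimerman: {\it The existence of an abelian variety over $\bar{\Q}$ isogenous to no Jacobian}, Annals of Math. 176 (2012) 637--650.

[19] Y. Yamamoto: {\it On unramified Galois extensions of quadratic number fields}, Osaka J. Math. 7 (1970) 57--76.

\end{document}
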